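\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hG}{\hat{G}}\newcommand{\hB}{\hat{B}}\newcommand{\hT}{\hat{T}}
\newcommand{\hN}{\hat{N}}\newcommand{\hU}{\hat{U}}
\newcommand{\hL}{\hat{L}}\newcommand{\hM}{\hat{M}}
\newcommand{\sG}{\mathsf{G}}\newcommand{\sB}{\mathsf{B}}
\newcommand{\sN}{\mathsf{N}}\newcommand{\sU}{\mathsf{U}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\dw}{\dot{w}}
\DeclareMathOperator{\h}{ht}
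\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Bessel functions from motivic Chern classes]{Bessel functions and Kloosterman sums from motivic Chern classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the Casselman--Shalika formula for the Bessel functions of the unramified principal series of a split $p$-adic group. The formula holds at every point of every relevant Bruhat cell. It writes the Bessel function as a product of two factors: a Kloosterman sum of a Levi subgroup, which does not depend on the representation, and the Euler characteristic of an ample line bundle multiplied by the motivic Chern class of a partial flag manifold of the Langlands dual group. The Levi subgroup and the line bundle are found by projecting a weight to the dominant chamber. We deduce a Selberg identity for all split groups and all relevant Weyl elements: a Kloosterman sum with arbitrary nondegenerate characters is an explicit Laurent polynomial in $q$ times a single primitive Kloosterman sum of a Levi subgroup. We also evaluate the $p$-adic oscillatory integral on Rietsch's mirror of $G/P$, obtaining a non-Archimedean version of the mirror symmetric Gamma formula. In an Appendix we specialize to the Steinberg representation.
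\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a non-Archimedean local field with uniformizer $\varpi$ and residue field $\mathbb{F}_q$. Let $G$ be a connected complex reductive group, with Borel subgroup $B$ and maximal torus $T$, and let $\hG$ be the split Langlands dual group over $F$. A generic representation of $\hG$ comes with two kinds of special functions. The Whittaker functions transform by a nondegenerate character $\psi$ of the maximal unipotent subgroup $\hN$ on one side, and the Bessel functions transform by $\psi$ on both sides. For the unramified principal series with parameter $\tau\in T$, the Casselman--Shalika formula \cite{CS} gives the normalized spherical Whittaker function at a dominant weight $\xi$:
\begin{equation}\label{E:CS}
\cW^\circ(\varpi^\xi)=q^{-\h(\xi)}\chi^*_\xi(\tau),\qquad \chi^*_\xi:=\chi(G/B,\cL_{-\xi}).
\end{equation}
Here $\cL_\lambda=G\times^B\C_\lambda$, and $\chi^*_\xi$ is the character of the dual of the irreducible representation $V_\xi$. Building on Brubaker, Bump and Licata \cite{BBL}, Mihalcea and Su \cite{MS} refined \eqref{E:CS} to a formula for the Iwahori-Whittaker functions in terms of the motivic Chern classes $MC_y$ of Schubert cells.

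In this paper we find the corresponding formula for the Bessel functions. These are the kernels in the Kuznetsov trace formula, and they are generating functions for Kloosterman sums. For $\GL_2$ they are given by a one-dimensional integral \cite{So}. They were constructed for $\GL_n$ by Baruch \cite{Ba1,Ba2} and for split groups by Lapid and Mao \cite{LM}; see also \cite{Ch}. In higher rank they have mostly been studied through their local expression by orbital integrals and the germ expansions of Jacquet and Ye \cite{JY}. We are not aware of an earlier closed formula in general rank.

We describe the results next; precise definitions are in \S\ref{ss:bessel}. The $\hN\times\hN$-orbits which can support a Bessel function are indexed by pairs $(P,t)$, where $P\supset B$ is a parabolic subgroup of $G$ with Levi subgroup $L$, and $t$ lies in the center of $\hL$. We regard the value $\cJ_P(t)$ of the Bessel function as a function of $\tau\in T$. For dominant weights $\xi,\eta$ there is also a normalized Kloosterman sum $\Kl_P(\xi,\eta;t)$. For $\GL_2$ it is $c^{-1}S(m,n;c)$, and $\xi,\eta$ record the valuations of $m,n$. The sums $\Kl_P(t):=\Kl_P(0,0;t)$ are called {\em primitive}. A superscript $M$ indicates the same object for a Levi subgroup $M$. Let $\cL_{2\rho_P}$ be the canonical bundle of $G/P$.

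\begin{thm}\label{thm:main1}
Let $\lambda$ be the valuation of $t$, let $\mu=\lambda+2\rho_P$, and let $\nu$ be the point of the dominant chamber closest to $\mu$. If $\nu-\mu$ is not in the root lattice, then $\cJ_P(t)=0$. Otherwise, let $Q\supset P$ be the parabolic subgroup such that $\cL_{-\nu}$ is ample on $G/Q$, and let $M$ be its Levi subgroup. Then
\[
\cJ_P(t)=(-q)^{-\dim G/Q}\cdot\Kl^M_P(t\varpi^{2\rho_Q-\nu})\cdot\chi\bigl(G/Q,\cL_{-\nu}\otimes MC_{-q}(G/Q)\bigr).
\]
\end{thm}

There is no restriction on the root system, on $F$, or on $\tau$. The last factor is the Hall--Littlewood polynomial $P_\nu(\tau^{-1};q)$. Thus, at any given point, the Bessel functions of all the unramified principal series are governed by one Hall--Littlewood polynomial, however rapidly they oscillate in $t$.

The first consequence concerns Kloosterman sums. Selberg's identity \cite{Se,Ku}
\[
S(m,n;c)=\sum_{d\mid(m,n,c)}d\,S(mn/d^2,1;c/d)
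\]
reduces a classical Kloosterman sum of prime power modulus to a Ramanujan sum or to a primitive sum. Kloosterman sums in higher rank were introduced in \cite{BFG,Fr,St}. There are explicit evaluations for $\GL_3$ \cite{BFG,DF}, the sums with trivial characters were computed for all split groups by D\k{a}browski and Reeder \cite{DR}, and there are nontrivial bounds for $\GL_n$ \cite{BM}. We obtain the exact dependence on the characters in general.

\begin{thm}\label{thm:main2}
Keep the notation of Theorem \ref{thm:main1}, and let $\xi,\eta$ be dominant. If $\nu-\mu$ is not in the root lattice, then $\Kl_P(\xi,\eta;t)=0$. Otherwise
\[
\Kl_P(\xi,\eta;t)=(-q)^{-\dim G/Q}\cdot m^{\xi}_{\nu,\eta}(q)\cdot\Kl^M_P(t\varpi^{2\rho_Q-\nu}),
\]
where
\[
m^{\xi}_{\nu,\eta}(q)=\sum_{i,j}(-1)^i(-q)^j\dim\Hom_G\bigl(V_\xi^*,\,H^i(G/Q,\textstyle\bigwedge^jT^*_{G/Q}\otimes\cL_{-\nu})\otimes V_\eta^*\bigr).
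\]
\end{thm}

The theorem also has content for primitive sums. For instance, the long element sum of $\GL_n$ with moduli $(\varpi^{c_1},\dots,\varpi^{c_{n-1}})$ either vanishes or reduces to a proper Levi subgroup, unless $c_i\ge i(n-i)$ for all $i$; see Example \ref{ex:GLn}. We do not evaluate the sums which remain. They include the classical Kloosterman and hyper-Kloosterman sums.

The second consequence concerns mirror symmetry. Rietsch \cite{Ri} constructed a mirror of $G/P$ inside $\hG$. It is a family of varieties $Y_t$ with a superpotential $\mathcal{F}$, and it is the parabolic geometric crystal of Berenstein and Kazhdan \cite{BK}. The mirror symmetric Gamma conjecture \cite{GI,Ir} predicts that the real oscillatory integrals on the mirror of a Fano manifold are governed by its Gamma class. Over $F$, the role of Euler's function is played by the Gelfand--Graev Gamma function $\Gamma(z)=(1-q^{-1}z^{-1})/(1-z)$. In this setting we obtain an exact formula; see \S\ref{sec:mirror} for the definition of the integral.

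\begin{thm}\label{thm:main3}
If $\cL_{-\lambda}\otimes\omega_{G/P}^{-1}$ is ample on $G/P$, then
\begin{align*}
\int_{Y_t}\psi_0(-\mathcal{F}(b))\,e^{-\val(b)}\,d^\times b&=\chi\bigl(G/P,\cL_{-\lambda}\otimes\lambda_{-q^{-1}}(T_{G/P})\bigr)\\
&=\sum_{w\in W/W_L}e^{-w\lambda}\prod_{\alpha\in R^+\setminus R_L}\Gamma(e^{w\alpha}).
\end{align*}
For arbitrary $t$ the integral equals $\cJ_P(t)$, so it is given by Theorem \ref{thm:main1}.
\end{thm}

The proof of Theorem \ref{thm:main1} has two steps. As in \cite{Ba2,LM}, we compute the Bessel function from the Whittaker function of a Howe vector. We use the Howe vector of smallest level, which lies in the Steinberg module of the finite group $\hG(\mathbb{F}_q)$. The first step determines its Whittaker function on the whole group (Proposition \ref{prop:howe}), starting from the Iwahori-fixed vector of the Steinberg module. The relation of the latter vector to Hall--Littlewood polynomials and to differential forms on $G/B$ is due to Li \cite{Li} and Reeder \cite{Re}; we derive it from the two formulas of \cite{MS}. A categorical relative of this step is the description of the bi-Whittaker category by Bezrukavnikov \cite{Be}.

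The second step is an analysis of supports (Proposition \ref{prop:descent}). Among the infinitely many Iwasawa cosets met by the Bessel integral, at most one contributes. Indeed, a contributing coset satisfies exactly the inequalities and equalities which characterize the closest point of the dominant chamber. What is left is an integral on the Levi subgroup, and it does not involve $\tau$.

\section{Preliminaries}
In this section we fix notation and state the known results which we use. Our conventions follow \cite{MS}.

\subsection{Flag varieties and motivic Chern classes}
Let $R\supset R^+$ be the roots of $G$ and of $B$, let $\alpha_i$ be the simple roots, and let $W$ be the Weyl group, with simple reflections $s_i$, length function $\ell$ and longest element $w_0$. Let $\rho$ and $\rho^\vee$ be the half sums of the positive roots and coroots, and put $\h(\lambda)=\langle\lambda,\rho^\vee\rangle$.

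Let $P\supset B$ be a parabolic subgroup with Levi subgroup $L\supset T$. Write $R_L$, $W_L$ and $w_{0,L}$ for the roots, the Weyl group and the longest element of $L$, and set
\[
w_P=w_{0,L}w_0,\qquad 2\rho_P=\sum_{\alpha\in R^+\setminus R_L}\alpha,\qquad d_P=\dim G/P,\qquad p_L=\sum_{w\in W_L}q^{\ell(w)}.
\]
Then $2\rho_P=\rho-w_P\rho$. We put $X=G/B$ and $d=\dim X$. If $Q\supset P$ has Levi subgroup $M$, a superscript $M$ refers to the group $M$ and its parabolic subgroup $P\cap M$. For example, $d=d^M+d_Q$ and $\rho_P=\rho^M_P+\rho_Q$.

The equivariant motivic Chern class $MC_y$ \cite{BSY,AMSS} is additive over decompositions into $T$-stable locally closed subsets. For a smooth projective $T$-variety $Z$ it equals $\lambda_y(T^*_Z)=\sum_j y^j[\bigwedge^jT^*_Z]\in K_T(Z)[y]$. In particular $MC_y(X)=\sum_wMC_y(X(w)^\circ)$, where $X(w)^\circ=BwB/B$. Equivariant Euler characteristics will be regarded as functions of $\tau\in T$.

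To a dominant $\nu\in X^*(T)$ we attach the parabolic subgroup $Q$ whose Levi subgroup $M$ has as simple roots the $\alpha_i$ with $\langle\nu,\alpha_i^\vee\rangle=0$. Put
\[
E_\nu:=\chi\bigl(G/Q,\cL_{-\nu}\otimes MC_{-q}(G/Q)\bigr)=\sum_{w\in W/W_M}e^{-w\nu}\prod_{\alpha\in R^+\setminus R_M}\frac{1-qe^{w\alpha}}{1-e^{w\alpha}}.
\]
The second equality is the localization formula. Macdonald's identity \cite{Ma} states that $\sum_{w\in W_M}\prod_{\alpha\in R^+\cap R_M}\frac{1-qe^{w\alpha}}{1-e^{w\alpha}}=p_M$. Therefore
\begin{equation}\label{E:push}
\chi\bigl(X,\cL_{-\nu}\otimes MC_{-q}(X)\bigr)=\sum_{w\in W}e^{-w\nu}\prod_{\alpha\in R^+}\frac{1-qe^{w\alpha}}{1-e^{w\alpha}}=p_ME_\nu .
\end{equation}

Fix a $W$-invariant inner product on $X^*(T)\otimes\mathbb{R}$. Denote by $\mu^+$ the point of the closed dominant chamber nearest to $\mu$. The map $\mu\mapsto\mu^+$ is known as the Langlands retraction.

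\begin{lemma}\label{lemma:retraction}
A dominant $\nu\in X^*(T)\otimes\mathbb{R}$ equals $\mu^+$ if and only if $\nu-\mu=\sum c_i\alpha_i$ with $c_i\ge0$ and $c_i\langle\nu,\alpha_i^\vee\rangle=0$ for all $i$. Moreover, $\langle\mu,\alpha_i^\vee\rangle=0$ implies $\langle\mu^+,\alpha_i^\vee\rangle=0$.
\end{lemma}
\begin{proof}
The point $\nu$ is nearest to $\mu$ exactly when $\mu-\nu$ lies in the outer normal cone of the chamber at $\nu$. This cone is spanned by the $-\alpha_i$ orthogonal to $\nu$, which proves the first claim. If $\langle\mu^+,\alpha_i^\vee\rangle>0$, then $c_i=0$, and so $\langle\mu,\alpha_i^\vee\rangle\ge\langle\mu^+,\alpha_i^\vee\rangle>0$.
\end{proof}

\subsection{The dual group}\label{ss:dual}
Let $\cO$ be the ring of integers of $F$. We take $\hG$ to be a pinned split group over $\cO$, with simple root subgroups $x_i$, and we use the same letter for a group and for its $F$-points. Thus we have subgroups $\hB=\hT\hN$ and $\hB^-=\hT\hN^-$. The parabolic subgroup dual to $P$ is $\hL\hU_P$, the opposite one is $\hL\hU_P^-$, and $\hN_L=\hN\cap\hL$. Let $K=\hG(\cO)$ and $K_L=K\cap\hL$, and let $K_1$ be the kernel of $K\to\hG(\mathbb{F}_q)$. Haar measures on unipotent groups give volume $1$ to the $\cO$-points.

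A weight $\lambda\in X^*(T)$ is a cocharacter of $\hT$, and it defines $\varpi^\lambda\in\hT$. For $b\in\hN^-\varpi^\lambda\hT(\cO)$ we write $\val(b)=\lambda$. We need the following standard fact on the Iwasawa decomposition; see e.g.\ \cite{DR}.

\begin{lemma}\label{lemma:iwasawa}
The set $\hN^-\cap\hN\varpi^\beta K$ is compact. It is empty unless $\beta\in\sum_i\Z_{\ge0}\alpha_i$, and it equals $\hN^-(\cO)$ if $\beta=0$.
\end{lemma}

Let $\sigma:\hN\to F$ be the homomorphism with $\sigma(x_i(u))=u$ which vanishes on the other positive root subgroups. Fix a character $\psi_0$ of $F$ which is trivial on $\cO$ but not on $\varpi^{-1}\cO$. We use two characters of $\hN$:
\[
\psi(n)=\psi_0(\sigma(n)),\qquad\phi(n)=\psi_0(\varpi^{-1}\sigma(n)).
\]

Let $\dw\in K$ be the Tits representative of $w\in W$. These representatives multiply when the lengths add, and $\dw x_j(u)\dw^{-1}=x_i(u)$ if $w\alpha_j=\alpha_i$ \cite[\S9.3]{Sp}. In particular $\dw_P=\dw_P^M\dw_Q$ for $P\subset Q$. The element $w_P^{-1}$ sends the simple roots of $L$ to simple roots, and it sends $R^+\setminus R_L$ to negative roots. Hence
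\begin{equation}\label{E:wP}
\begin{gathered}
\dw_P\hN\dw_P^{-1}=\hN_L\hU_P^-,\qquad \dw_P\hB^-\dw_P^{-1}=\hU_P(\hB^-\cap\hL),\\
\sigma(\dw_P^{-1}n\dw_P)=\sigma(n)\quad\text{for }n\in\hN_L .
\end{gathered}
\end{equation}
Put $\hN^P:=\dw_P^{-1}\hU_P^-\dw_P$, so that $\hN=(\dw_P^{-1}\hN_L\dw_P)\cdot\hN^P$. The compact open subgroups $N_m:=\varpi^{-2m\rho}\hN(\cO)\varpi^{2m\rho}$, $m\ge0$, exhaust $\hN$ and are compatible with this factorization.

\subsection{Iwahori-Whittaker functions}
For $\tau\in T$, let $I_\tau$ be the space of locally constant functions $f:\hG\to\C$ such that
\[
f(bg)=q^{\h(\val b)}e^{-\val(b)}(\tau)f(g)\qquad(b\in\hB^-),
\]
with the action $\pi$ by right translation. This is the principal series denoted $I(\tau^{-1})$ in \cite{MS}. Let $\theta$ be $\psi$ or $\phi$. By Rodier \cite{Ro} and Casselman--Shalika \cite[\S\S1--2]{CS}, the following hold for every $\tau$. The space of $(\hN,\theta)$-coinvariants of $I_\tau$ is one-dimensional. Its dual is spanned by
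\[
\Omega^\theta(f)=\lim_{m\to\infty}\int_{N_m}f(n)\theta(n)^{-1}dn,
\]
where the sequence is eventually constant. If $f|_K$ is fixed, $\Omega^\theta(f)$ is holomorphic in $\tau$. The {\em Whittaker functions} of $I_\tau$ are the functions $\cW(g)=\Omega^\psi(\pi(g)f)$, for $f\in I_\tau$.

Let $I\subset K$ be the preimage of $\hB(\mathbb{F}_q)$, and let $\Phi_w\in I_\tau$ be the $I$-fixed vector supported on $\hB^-\dw I$ with $\Phi_w(\dw)=1$. Consider the Demazure--Lusztig operators
\begin{align*}
\widetilde{T}_{i,y}(e^\lambda)&=\frac{(1+ye^{\alpha_i})e^{s_i\lambda}-(1+y)e^\lambda}{1-e^{-\alpha_i}},\\
\widetilde{T}^\vee_{i,y}(e^\lambda)&=\frac{(1+ye^{-\alpha_i})e^{s_i\lambda}-(1+y)e^\lambda}{1-e^{-\alpha_i}}.
\end{align*}
They satisfy the braid relations, so they define operators $\widetilde{T}_{w,y}$ and $\widetilde{T}^\vee_{w,y}$ for $w\in W$.

\begin{thm}[{\cite{BBL}, \cite[Theorem 1.1 and \S5.2]{MS}}]\label{thm:MS}
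Let $w\in W$.

(a) For any weight $\lambda$, $\chi(X,\cL_\lambda\otimes MC_y(X(w)^\circ))=\widetilde{T}^\vee_{w,y}(e^\lambda)$.

(b) For any dominant weight $\xi$, $\Omega^\psi(\pi(\varpi^\xi)\Phi_w)=q^{-\h(\xi)}\,\widetilde{T}_{w,-q^{-1}}(e^{-\xi})$.
\end{thm}

Part (b) is stated in {\em loc.\ cit.} for regular $\tau$, and it extends to all $\tau$ by continuity. For dominant $\xi$, let $\Theta_\xi$ be the function supported on $\hN\varpi^\xi K$ with $\Theta_\xi(n\varpi^\xi k)=q^{-\h(\xi)}\psi(n)$. The Casselman--Shalika formula implies that
\begin{equation}\label{E:spherical}
\cW^\circ=\sum_{\xi\text{ dominant}}\chi^*_\xi(\tau)\,\Theta_\xi
\end{equation}
is a Whittaker function of $I_\tau$ whenever $\prod_{\alpha\in R^+}(1-q^{-1}e^\alpha(\tau))\ne0$.

\subsection{Bessel functions and Kloosterman sums}\label{ss:bessel}
Fix $P$ and an element $t$ in the center of $\hL$, and let $\lambda=\val(t)$. It is well known that the elements $t\dw_P$ represent all double cosets in $\hN\backslash\hG/\hN$ which carry a nonzero function transforming by $\psi$ on both sides.

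\begin{defin}\label{def:bessel}
The value $\cJ_P(t)=\cJ_P(t)(\tau)$ of the {\em Bessel function} is the scalar such that, for each Whittaker function $\cW$ of $I_\tau$ and all sufficiently large $m$,
\[
\int_{N_m\cap\hN^P}\cW(t\dw_Pn)\psi(n)^{-1}dn=q^{-\h(\lambda)}\,\cJ_P(t)\,\cW(1).
\]
\end{defin}

Up to the factor $q^{-\h(\lambda)}$ this is the usual definition; cf.\ \cite{Ba2,LM}. The existence of the scalar will be part of Proposition \ref{prop:descent}.

Now let $\xi,\eta$ be dominant. The character $\psi_\xi(n):=\psi(\varpi^\xi n\varpi^{-\xi})^{-1}$ is trivial on $\hN(\cO)$. Put $c=\varpi^{-\xi}t\dw_P\varpi^\eta$. Then $c\in\varpi^{-\beta}K$, where $\beta:=\xi-\lambda-w_P\eta$ is called the {\em modulus}.

\begin{defin}\label{def:kl}
The {\em normalized Kloosterman sum} is
\[
\Kl_P(\xi,\eta;t)=q^{-\h(\beta)}\sum_{n_1cn_2}\psi_\xi(n_1)\psi_\eta(n_2),
\]
where $n_1\in\hN$, $n_2\in\hN^P$, and $n_1cn_2$ runs over $\hN(\cO)\backslash(\hN c\hN^P\cap K)/\hN^P(\cO)$. We write $\Kl_P(t)=\Kl_P(0,0;t)$.
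\end{defin}

The sum is finite by Lemma \ref{lemma:iwasawa}. Apart from the factor $q^{-\h(\beta)}$, it is the local Kloosterman sum of \cite{St,DR}. If the center of $\hG$ is a torus, as for $\GL_n$, then any Kloosterman sum attached to a compatible pair of nondegenerate characters takes this form after conjugating the characters by $\hT(\cO)$.

\begin{rem}\label{rem:rho}
The split group $\hG'=\hG\rtimes\hT_{\mathrm{ad}}$ has the same unipotent subgroups as $\hG$, and its dual is a central extension of $G$ by a torus. Each $I_\tau$ is the restriction of an unramified principal series of $\hG'$. Passing to $\hG'$ changes neither the Bessel functions, nor the Kloosterman sums, nor $\mu^+$, nor $E_\nu$. Therefore we may and do assume that there is a weight $\varrho\in X^*(T)$ with $\langle\varrho,\alpha_i^\vee\rangle=1$ for all $i$. Then
\[
\phi(n)=\psi(\varpi^{-\varrho}n\varpi^{\varrho}),\qquad\varrho-w_P\varrho=2\rho_P .
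\]
The same $\varrho$ serves for every standard Levi subgroup.
\end{rem}

\section{The Steinberg module and motivic Chern classes}
In this section we compute one Whittaker function on all of $\hG$. We work with the character $\phi$, and abbreviate $\Omega_\nu:=\Omega^\phi\circ\pi(\varpi^\nu)$. Thus
\begin{equation}\label{E:equiv}
\Omega_\nu(\pi(n)f)=\phi(\varpi^\nu n\varpi^{-\nu})\,\Omega_\nu(f)\qquad(n\in\hN).
\end{equation}
We first combine the two parts of Theorem \ref{thm:MS}.

\begin{lemma}\label{lemma:cells}
If $\nu$ is strictly dominant and $w\in W$, then
\[
(-q)^{\ell(w)}\,\Omega_\nu(\Phi_w)=q^{-\h(\nu)}\chi\bigl(X,\cL_{-\nu}\otimes MC_{-q}(X(w)^\circ)\bigr).
\]
\end{lemma}
\begin{proof}
We have $\Omega^\phi=q^{-\h(\varrho)}e^{-\varrho}\,\Omega^\psi\circ\pi(\varpi^{-\varrho})$. Indeed, both sides are $(\hN,\phi)$-equivariant, and the substitution $n\mapsto\varpi^\varrho n\varpi^{-\varrho}$ shows that they agree on functions supported in $\hB^-\hN$. Since $\nu-\varrho$ is dominant, Theorem \ref{thm:MS}(b) gives
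\[
\Omega_\nu(\Phi_w)=q^{-\h(\nu)}e^{-\varrho}\,\widetilde{T}_{w,-q^{-1}}(e^{\varrho-\nu}).
\]
From $s_i\varrho=\varrho-\alpha_i$ we get the identity of operators $y^{-1}e^{-\varrho}\,\widetilde{T}_{i,y}\,e^{\varrho}=\widetilde{T}^\vee_{i,y^{-1}}$; cf.\ \cite[\S3]{MS}. Apply it $\ell(w)$ times with $y=-q^{-1}$, and then use Theorem \ref{thm:MS}(a).
\end{proof}

Write $\sG,\sB^-,\sN,\dots$ for the groups of $\mathbb{F}_q$-points of $\hG,\hB^-,\hN,\dots$. Restriction to $K$ identifies $I_\tau^{K_1}$ with the $\sG$-module of functions on $\sB^-\backslash\sG$. The vector $\Phi_w$ becomes the characteristic function of $\sB^-\dw\sN$. The character $\phi$ descends from $\hN(\cO)$ to $\sN$, where it is nontrivial on each simple root subgroup.

The {\em Steinberg module} $\St\subset I_\tau^{K_1}$ consists of the functions whose sum over each fibre of each projection $\sB^-\backslash\sG\to\mathsf{P}_i^-\backslash\sG$ is zero. Here $\mathsf{P}_i^-\supset\sB^-$ are the minimal parabolic subgroups. Explicitly, the condition is
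\begin{equation}\label{E:harmonic}
f(\dot{s}_ig)+\sum_{u\in\mathbb{F}_q}f(x_i(u)g)=0\qquad\text{for all }i\text{ and all }g\in\sG.
\end{equation}
This subspace is stable under $\sG$. Define $v,f_\phi\in I_\tau^{K_1}$ by
\[
v(g)=(-q)^{-\ell(w)}\ \text{ for }g\in\sB^-\dw\sB^-,\qquad
f_\phi(g)=\begin{cases}\phi(n)&\text{if }g\in\sB^-n,\ n\in\sN,\\0&\text{if }g\notin\sB^-\sN.\end{cases}
\]
The next lemma collects classical facts; we include the short proofs.

\begin{lemma}\label{lemma:St}
(a) The vectors $v$ and $f_\phi$ belong to $\St$.

(b) Each character of $\sN$ occurs in $\St$ at most once.

(c) The average of $v$ over $\sN$ is $q^{-2d}\sum_w(-q)^{\ell(w)}\Phi_w$.

(d) For $f\in I_\tau^{K_1}$ we have $\Omega^\phi(f)=q^{-d}\sum_{n\in\sN}f(n)\phi(n)^{-1}$.
\end{lemma}
\begin{proof}
(a) A fibre of the $i$th projection has one point in $\sB^-\dw\sB^-$ and $q$ points in $\sB^-\dot{s}_i\dw\sB^-$, for some $w$ with $s_iw>w$. So the sum of $v$ over it is zero. The sum of $f_\phi$ over the fibre through $n\in\sN$ is $\sum_u\phi(x_i(u)n)=0$, and $f_\phi$ vanishes on the other fibres.

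(b) If $s_iw>w$, then $x_i(u)\dw\in\dw\sN$. Hence \eqref{E:harmonic} expresses the values of $f\in\St$ on $\dot{s}_i\dw\sN$ through its values on $\dw\sN$. It follows that restriction to $\sN$ embeds $\St$ in the regular representation of $\sN$.

(c) The average lies in $\St$ and has the form $\sum a_w\Phi_w$. By \eqref{E:harmonic}, $a_{s_iw}=-qa_w$ when $s_iw>w$. The point $\sB^-\dw_0$ is fixed by $\sN$, so $a_{w_0}=v(\dw_0)=(-q)^{-d}$.

(d) The vector $f'=q^{-d}\sum_n\phi(n)^{-1}\pi(n)f$ transforms by $\phi$ under $\sN$, and $\Omega^\phi(f')=\Omega^\phi(f)$. For $w\ne 1$ the stabilizer of $\sB^-\dw$ in $\sN$ contains a simple root subgroup, so $f'$ vanishes on $\sB^-\dw\sN$. Thus $f'=f'(1)f_\phi$. As a function on $\hG$, $f_\phi$ has support $\hB^-\hN(\cO)$, and therefore $\Omega^\phi(f_\phi)=1$.
\end{proof}

The following is a form of the formula of Li \cite{Li} and Reeder \cite{Re}. It is important for us that it holds on the walls of the dominant chamber.

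\begin{prop}\label{prop:sign}
For every dominant $\nu$,
\[
\Omega_\nu(v)=q^{-2d-\h(\nu)}\chi\bigl(X,\cL_{-\nu}\otimes MC_{-q}(X)\bigr).
\]
\end{prop}
\begin{proof}
If $\nu$ is strictly dominant, $\Omega_\nu$ is $\hN(\cO)$-invariant by \eqref{E:equiv}. The claim then follows from Lemma \ref{lemma:St}(c), Lemma \ref{lemma:cells} and the additivity of $MC_y$.

For the general case, note that $v$ is fixed by the opposite Iwahori subgroup $I^-=(\hN\cap K_1)\hT(\cO)\hN^-(\cO)$. For dominant $\nu$, let $A_\nu$ be the operator on the finite-dimensional space $I_\tau^{I^-}$ given by $\pi(\varpi^\nu)$ followed by averaging over $I^-$. These operators are invertible and satisfy $A_\nu A_{\nu'}=A_{\nu+\nu'}$ \cite{IM}. The vector $\pi(\varpi^\nu)v$ is already fixed by $\hT(\cO)\hN^-(\cO)$, and $\phi$ is trivial on $\hN\cap K_1$. Hence $\Omega_\nu(v)=\Omega^\phi(A_\nu v)$.

Now replace $\nu$ by $\nu+j\varrho$, $j\ge0$, in both sides of the claimed formula. The left side is $\Omega^\phi(A_\varrho^jA_\nu v)$, so as a sequence in $j$ it satisfies a linear recurrence whose characteristic polynomial has nonzero constant term. The same is true of the right side, because $\cL_{-\varrho}$ acts invertibly on the finite-dimensional specialization of $K_T(X)$ at $\tau$. The difference of the two sides satisfies such a recurrence and vanishes for $j\ge1$. Hence it vanishes for $j=0$.
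\end{proof}

Taking $\nu=0$, and using \eqref{E:push} and Lemma \ref{lemma:St}(d), we obtain
\begin{equation}\label{E:gauss}
q^{-d}\sum_{n\in\sN}v(n)\phi(n)^{-1}=q^{-2d}p_G .
\end{equation}

We can now compute the function
\[
H(g):=\Omega^\phi(\pi(g)f_\phi).
\]
It satisfies $H(1)=1$ and $H(ngn')=\phi(n)\phi(n')H(g)$ for $n\in\hN$ and $n'\in\hN(\cO)$. By Lemma \ref{lemma:St}(d), its restriction to $\hN K$ does not depend on $\tau$.

\begin{prop}\label{prop:howe}
If $\nu$ is not dominant, $H$ vanishes on $\hN\varpi^\nu K$. Let $\nu$ be dominant, with associated subgroups $Q$ and $M$. Then:

(a) on $\hN\varpi^\nu K$, the function $H$ is supported in $\hN\varpi^\nu K_M\hU_Q^-(\cO)\dw_Q$;

(b) for $k\in K_M$ we have $H(\varpi^\nu k\dw_Q)=(-q)^{-d_Q}q^{-\h(\nu)}E_\nu\cdot H^M(k)$.
\end{prop}
\begin{proof}
For $k\in K$ we have $H(\varpi^\nu k)=\Omega_\nu(\pi(k)f_\phi)$, and $\pi(k)f_\phi\in\St$. If $\nu$ is not dominant, the character in \eqref{E:equiv} is nontrivial on $\hN\cap K_1$, so $\Omega_\nu$ vanishes on $I_\tau^{K_1}$.

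Let $\nu$ be dominant. By \eqref{E:equiv}, the restriction of $\Omega_\nu$ to $\St$ is invariant under $\sU_Q$ and transforms by $\phi$ under $\sN_M$. Since $\dw_Q^{-1}\sU_Q\dw_Q\subset\sB^-$, the same holds for the functional
\[
\Lambda(f):=q^{-d^M}\sum_{n\in\sN_M}f(\dw_Q^{-1}n)\phi(n)^{-1}.
\]
The element $w_Q^{-1}$ is minimal in its coset $w_Q^{-1}W_M$. Thus $\ell(w_Q^{-1}w)=d_Q+\ell(w)$ for $w\in W_M$, and $v(\dw_Q^{-1}g)=(-q)^{-d_Q}v^M(g)$ for $g\in\sM$. By \eqref{E:gauss} for the group $M$,
\[
\Lambda(v)=(-q)^{-d_Q}q^{-2d^M}p_M\ne0 .
\]
On the other hand, $\Omega_\nu(v)=q^{-2d-\h(\nu)}p_ME_\nu$ by Proposition \ref{prop:sign} and \eqref{E:push}. By Lemma \ref{lemma:St}(b) the two functionals are proportional on $\St$. Comparing their values at $v$, we find that for all $k\in K$
\begin{equation}\label{E:H}
H(\varpi^\nu k)=(-q)^{-d_Q}q^{-\h(\nu)}E_\nu\cdot q^{-d^M}\sum_{n\in\sN_M}f_\phi(\dw_Q^{-1}nk)\phi(n)^{-1}.
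\end{equation}

If this is nonzero, the reduction of $k$ lies in $\sN_M\dw_Q\sB^-\sN$. By \eqref{E:wP}, the reduction of $k\dw_Q^{-1}$ then lies in $\sU_Q\sM\sU_Q^-$. The product map $\hU_Q\times\hM\times\hU^-_Q\to\hG$ is an open immersion over $\cO$, so $k\dw_Q^{-1}\in\hU_Q(\cO)K_M\hU_Q^-(\cO)$. This proves (a).

Again by \eqref{E:wP}, $f_\phi(\dw_Q^{-1}g\dw_Q)=f_\phi^M(g)$ for $g\in\sM$. Part (b) now follows from \eqref{E:H} and from Lemma \ref{lemma:St}(d) for $M$.
\end{proof}

\section{Formulas for Bessel functions and Kloosterman sums}
In this section we prove Theorems \ref{thm:main1} and \ref{thm:main2}. Fix $P$ and $t$, and put
\[
\lambda=\val(t),\qquad\mu=\lambda+2\rho_P,\qquad\nu=\mu^+.
\]
When $\nu-\mu$ lies in the root lattice, let $Q$ and $M$ be attached to $\nu$, and put $t'=t\varpi^{2\rho_Q-\nu}$. Since $\mu$ is orthogonal to the coroots of $L$, Lemma \ref{lemma:retraction} shows that $P\subset Q$. In particular $t'$ is central in $\hL$.

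\subsection{Descent to a Levi subgroup}

\begin{prop}\label{prop:descent}
The scalar $\cJ_P(t)$ exists for every $\tau$. It vanishes if $\nu-\mu$ is not in the root lattice. Otherwise
\[
\cJ_P(t)=(-q)^{-d_Q}E_\nu\cdot\cJ^M_P(t'),
\]
and $\cJ_P^M(t')$ does not depend on $\tau$.
\end{prop}
\begin{proof}
Put $g:=\varpi^\varrho t\dw_P\varpi^{-\varrho}=t\varpi^{2\rho_P}\dw_P$.

{\em Step 1: the support.} Suppose that $n\in\hN^P$ and $H(gn)\ne0$. By Proposition \ref{prop:howe}(a) there is a dominant weight $\nu_1$, with associated subgroups $Q_1$ and $M_1$, such that
\begin{equation}\label{E:support}
gn\in\hU_{Q_1}\cdot\hN_{M_1}\varpi^{\nu_1}K_{M_1}\cdot\hU_{Q_1}^-(\cO)\cdot\dw_{Q_1}.
\end{equation}
By \eqref{E:wP}, the right side lies in the union of the Bruhat cells $\hB\dw\hB$ with $w\in W_{M_1}w_0$. The left side lies in the cell of $w_{0,L}w_0$. Hence $P\subset Q_1$.

We may therefore write $g=g_1\dw_{Q_1}$, with $g_1=t\varpi^{2\rho_P}\dw_P^{M_1}\in\hM_1$. There is also a unique factorization
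\begin{equation}\label{E:factor}
n=\dw_{Q_1}^{-1}\,n_1u\,\dw_{Q_1},\qquad n_1\in\hN^{P,M_1},\quad u\in\hU_{Q_1}^-,
\end{equation}
where $\hN^{P,M_1}\subset\hN_{M_1}$ is the analogue of $\hN^P$ for $M_1$. Then $gn=g_1n_1u\dw_{Q_1}$. Compare this with \eqref{E:support}. Since factorizations in $\hU_{Q_1}\hM_1\hU_{Q_1}^-$ are unique,
\begin{equation}\label{E:conditions}
u\in\hU_{Q_1}^-(\cO)\qquad\text{and}\qquad g_1n_1\in\hN_{M_1}\varpi^{\nu_1}K_{M_1}.
\end{equation}
Now $g_1n_1=t\varpi^{2\rho_P}u_1\dw_P^{M_1}$ for some $u_1\in\hN^-\cap\hM_1$. The second condition in \eqref{E:conditions} says that $u_1\in\hN_{M_1}\varpi^{\nu_1-\mu}K_{M_1}$. By Lemma \ref{lemma:iwasawa} for $M_1$, the weight $\nu_1-\mu$ is a nonnegative integral combination of the simple roots of $M_1$. These are the simple roots orthogonal to $\nu_1$. Lemma \ref{lemma:retraction} now gives $\nu_1=\nu$.

We have shown that $H(gn)$ vanishes for all $n\in\hN^P$ unless $\nu-\mu$ is in the root lattice, and that in the latter case
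\begin{equation}\label{E:onecoset}
H(gn)\ne0\quad\Longrightarrow\quad gn\in\hN\varpi^\nu K.
\end{equation}
By Lemma \ref{lemma:iwasawa}, the function $n\mapsto H(gn)$ has compact support in $\hN^P$.

{\em Step 2: existence.} For $f\in I_\tau$ let
\[
e_mf=\vol(N_m)^{-1}\int_{N_m}\psi(n)^{-1}\pi(n)f\,dn.
\]
Let $\cW$ be the Whittaker function of $f$. By \eqref{E:wP}, the function $\cW(t\dw_Pn)\psi(n)^{-1}$ of $n\in\hN$ is left invariant under $\dw_P^{-1}\hN_L\dw_P$. Hence
\begin{equation}\label{E:average}
\int_{N_m\cap\hN^P}\cW(t\dw_Pn)\psi(n)^{-1}dn=\vol(N_m\cap\hN^P)\,\Omega^\psi(\pi(t\dw_P)e_mf).
\end{equation}
If $\cW(1)=0$, then $f$ is zero in the one-dimensional space of coinvariants. So $f$ is a sum of vectors of the form $\pi(n)f'-\psi(n)f'$, and $e_mf=0$ for large $m$. It therefore suffices to check Definition \ref{def:bessel} on one Whittaker function with $\cW(1)=1$.

We take $\cW(x)=H(\varpi^\varrho x\varpi^{-\varrho})$. This is a Whittaker function of $I_\tau$, because $\Omega^\phi\circ\pi(\varpi^\varrho)$ is a multiple of $\Omega^\psi$. By Step 1 its integrals stabilize. Conjugation by $\varpi^\varrho$ multiplies volumes in $\hN^P$ by $q^{-\h(\varrho-w_P\varrho)}=q^{-\h(2\rho_P)}$. Thus $\cJ_P(t)$ exists, and
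\begin{equation}\label{E:JH}
\cJ_P(t)=q^{\h(\mu)}\int_{\hN^P}H(gn)\phi(n)^{-1}dn .
\end{equation}
The vanishing statement follows from Step 1.

{\em Step 3: descent.} Assume that $\nu-\mu$ is in the root lattice, and use the notation of Step 1 with $Q_1=Q$. Apply Steps 1 and 2 to the group $M$ and the element $t'$. The role of $g$ is played by
\[
g':=t'\varpi^{2\rho_P^M}\dw_P^M=\varpi^{-\nu}g_1,
\]
and the role of $\mu$ by $\mu-\nu$. By Lemma \ref{lemma:retraction}, the $M$-dominant point nearest to $\mu-\nu$ is $0$. Since $\mu-\nu$ is a combination of roots of $M$, its heights for $M$ and for $G$ agree. So \eqref{E:JH} becomes
\begin{equation}\label{E:JM}
\cJ_P^M(t')=q^{\h(\mu-\nu)}\int_{\hN^{P,M}}H^M(g'n_1)\phi(n_1)^{-1}dn_1 .
\end{equation}
By \eqref{E:onecoset}, the integrand is supported on the set $D=\{n_1:g'n_1\in\hN_MK_M\}$. The restriction of $H^M$ to $\hN_MK_M$ is independent of $\tau$, hence so is $\cJ_P^M(t')$.

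Return to \eqref{E:JH} and use the coordinates \eqref{E:factor}. The element $\varpi^\nu$ is central in $\hM$. So \eqref{E:conditions} says that the integrand is supported on $D\times\hU_Q^-(\cO)$. On this set it does not depend on $u$, because $H$ transforms by $\phi$ under $\hN(\cO)$ on the right. For $n_1\in D$, Proposition \ref{prop:howe}(b) and \eqref{E:wP} give its value:
\[
H(\varpi^\nu g'n_1\dw_Q)\,\phi(n_1)^{-1}=(-q)^{-d_Q}q^{-\h(\nu)}E_\nu\cdot H^M(g'n_1)\phi(n_1)^{-1}.
\]
Integrating over $D$ and comparing with \eqref{E:JM} finishes the proof.
\end{proof}

\subsection{Kloosterman sums}
By Proposition \ref{prop:descent}, $\cJ_P(t)$ is a $W$-invariant regular function on $T$. The next result is a local form of the Kuznetsov formula. It says that the Kloosterman sums are the matrix entries of multiplication by this function.

\begin{prop}\label{prop:kuznetsov}
For every dominant $\eta$,
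\[
\cJ_P(t)\cdot\chi^*_\eta=\sum_{\xi\text{ dominant}}\Kl_P(\xi,\eta;t)\,\chi^*_\xi ,
\]
and only finitely many terms are nonzero.
\end{prop}
\begin{proof}
Put
\[
a_{\xi,m}=\int_{N_m\cap\hN^P}\Theta_\xi(t\dw_Pn\varpi^\eta)\psi(n)^{-1}dn .
\]
For fixed $m$, finitely many $a_{\xi,m}$ are nonzero. Apply Definition \ref{def:bessel} to the right translate of \eqref{E:spherical} by $\varpi^\eta$. We find that each $\tau$ in a dense Zariski open subset of $T$ satisfies
\begin{equation}\label{E:truncated}
q^{-\h(\lambda+\eta)}\cJ_P(t)\,\chi_\eta^*=\sum_\xi a_{\xi,m}\,\chi^*_\xi
\end{equation}
for all large $m$. For each $m_0$, the set of $\tau$ satisfying \eqref{E:truncated} for all $m\ge m_0$ is Zariski closed. The complex torus $T$ is not a countable union of proper closed subsets, so one of these sets is $T$. Since the characters $\chi^*_\xi$ are linearly independent, the coefficient of $\chi_\xi^*$ on the left side of \eqref{E:truncated} is $\lim_ma_{\xi,m}$.

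To compute the limit, substitute $n=\varpi^\eta n_2\varpi^{-\eta}$, so that $dn=q^{-\h(\eta-w_P\eta)}dn_2$. In the notation of Definition \ref{def:kl}, $t\dw_Pn\varpi^\eta=\varpi^\xi cn_2$. The integrand vanishes unless $n_1cn_2\in K$ for some $n_1\in\hN$, and then it equals $q^{-\h(\xi)}\psi_\xi(n_1)\psi_\eta(n_2)$. Therefore
\[
\lim_ma_{\xi,m}=q^{-\h(\xi+\eta-w_P\eta)}\,q^{\h(\beta)}\Kl_P(\xi,\eta;t)=q^{-\h(\lambda+\eta)}\Kl_P(\xi,\eta;t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main1} and \ref{thm:main2}]
If $\nu-\mu$ is not in the root lattice, both statements follow from Propositions \ref{prop:descent} and \ref{prop:kuznetsov}. Otherwise, the function $\cJ^M_P(t')$ is constant by Proposition \ref{prop:descent}. Proposition \ref{prop:kuznetsov} for the group $M$, with $\eta=0$, shows that the constant is $\Kl_P^M(t')$. This proves Theorem \ref{thm:main1}.

By definition, $m^\xi_{\nu,\eta}(q)$ is the coefficient of $\chi^*_\xi$ in $E_\nu\chi^*_\eta$. Hence Theorem \ref{thm:main2} follows from Theorem \ref{thm:main1} and Proposition \ref{prop:kuznetsov}.
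\end{proof}

Call a primitive sum $\Kl_P(t)$ {\em reduced} if its modulus $\beta$ satisfies $\beta-2\rho_P\in\sum_i\Z_{\ge0}\alpha_i$. The sum $\Kl_P^M(t')$ has modulus $2\rho^M_P+\nu-\mu$, so it is reduced for $M$. Thus all the Kloosterman sums of Definition \ref{def:kl} are expressed through reduced ones. We record the two extreme cases, and an estimate which is uniform in one of the characters.

\begin{cor}\label{cor:extremes}
Assume that $\nu-\mu$ is in the root lattice.

(a) If $\cL_{-\mu}$ is ample on $G/P$, then
\[
\cJ_P(t)=\chi\bigl(G/P,\cL_{-\lambda}\otimes\lambda_{-q^{-1}}(T_{G/P})\bigr).
\]
Each $\Kl_P(\xi,\eta;t)$ is then a polynomial in $q^{-1}$, whose coefficients are integers depending only on $G,P,\lambda,\xi,\eta$.

(b) If $Q=G$, then $\Kl_P(\xi,\eta;t)$ equals $\Kl_P(t\varpi^{-\nu})$ for $\xi=\eta+\nu$, and it vanishes for all other $\xi$.

(c) In all cases, $\sum_\xi|\Kl_P(\xi,0;t)|\le(1+q^{-1})^{d_Q}\,|\Kl^M_P(t')|$, and at most $2^{d_Q}$ terms are nonzero.
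\end{cor}
\begin{proof}
In (a) we have $\nu=\mu$, $Q=P$ and $t'\in\hT(\cO)$, so $\Kl_P^M(t')=1$. Now use the identity $\lambda_{-q}(T^*_{G/P})=(-q)^{d_P}\cL_{2\rho_P}\otimes\lambda_{-q^{-1}}(T_{G/P})$. In (b) the weight $\nu$ is $W$-invariant and $E_\nu=e^{-\nu}$. For (c), pulling back to $X$ gives
\begin{equation}\label{E:subsets}
E_\nu=\sum_{S\subset R^+\setminus R_M}(-q)^{|S|}\,\chi\bigl(X,\cL_{-\nu+\sum_{\alpha\in S}\alpha}\bigr).
\end{equation}
By the Weyl character formula, each Euler characteristic on the right is $0$ or $\pm\chi^*_\xi$ for some $\xi$.
\end{proof}

\begin{example}\label{ex:GLn}
Let $G=\GL_n$, $P=B$ and $\xi=\eta=0$, and let the modulus be $\beta=\sum c_i\alpha_i$. Put $c_0=c_n=0$. Then $\mu=\sum(i(n-i)-c_i)\alpha_i$. By Lemma \ref{lemma:retraction}, $\nu=\sum b(i)\alpha_i$, where $b$ is the least concave function on $[0,n]$ with $b(i)\ge i(n-i)-c_i$ for $i=0,\dots,n$. The Kloosterman sum vanishes unless all the slopes of $b$ are integers. If they are, the sum is a Laurent polynomial in $q$ times a product of reduced sums for the groups $\GL_r$, one for each edge of horizontal length $r$ in the graph of $b$. There is a single edge exactly when $c_i\ge i(n-i)$ for all $i$.
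\end{example}

\begin{example}
Let $G=\GL_3$, $P=B$, $\eta=0$ and $\beta=\alpha_1+\alpha_2$. Then $\mu=\xi+\alpha_1+\alpha_2$ is strictly dominant. From \eqref{E:subsets} we get $q^2\Kl_B(\xi,0;t)=1+(k-1)q$, where $k$ is the number of simple coroots orthogonal to $\xi$. For $\xi=0$ this is the known value $q+1$ of the long element sum with moduli $(\varpi,\varpi)$ \cite{BFG}.
\end{example}

\section{Oscillatory integrals on the mirror of $G/P$}\label{sec:mirror}
In this section we prove Theorem \ref{thm:main3}. The mirror of $G/P$ \cite{BK,Ri} is the family
\[
Y_t=\hB^-\cap\hN t\dw_P\hN,\qquad\mathcal{F}(n_1t\dw_Pn_2)=\sigma(n_1)+\sigma(n_2),
\]
where $t$ varies in the center of $\hL$. The superpotential $\mathcal{F}$ is well defined by \eqref{E:wP}. Sending $b=n_1t\dw_Pn_2$ to the class $u$ of $n_1$ in $\hN/\hN_L\simeq\hU_P$ identifies $Y_t$ with an open subset of $\hU_P$. We use the measure
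\[
d^\times b=q^{\h(\val(b)+\lambda)}du .
\]
An integral over $Y_t$ means the common value of the integrals over the compact sets $\hB^-\cap N_{m'}t\dw_PN_m$, for $m$ large and $m'$ large in terms of $m$. The existence of this value is part of the theorem.

For example, if $G/P=\mathbb{P}^1$, then $Y_t=F^\times$, $\mathcal{F}=u+t/u$ and $d^\times b=du/|u|$. The function $\Gamma(z)$ of the Introduction is the principal value of $\int_{F^\times}\psi_0(u)z^{\val(u)}du/|u|$.

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Put $g=t\dw_P$. Let $f_m\in I_\tau$ be the function supported on $\hB^-N_m$ with $f_m(n)=\psi(n)$ for $n\in N_m$. Then $\Omega^\psi(f_0)=1$ and $e_mf_0=\vol(N_m)^{-1}f_m$. The element $w_P^{-1}$ preserves the heights of the roots of $\hL$, so $\hN_L\cap gN_mg^{-1}=\hN_L\cap N_m$. In particular $\vol(N_m)=\vol(N_m\cap\hN^P)\vol(N_m\cap\hN_L)$. By \eqref{E:average} and the definition of $\Omega^\psi$, for $m'\gg m\gg0$ we have
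\[
q^{-\h(\lambda)}\cJ_P(t)=\frac{1}{\vol(N_m\cap\hN_L)}\int_{N_{m'}}f_m(ng)\psi(n)^{-1}dn .
\]
The integrand vanishes unless $ng=bn'$ with $b\in\hB^-$ and $n'\in N_m$. In that case $b\in\hB^-\cap N_{m'}gN_m$, and the integrand equals
\[
q^{\h(\val b)}e^{-\val(b)}\psi_0(-\mathcal{F}(b)).
\]
The elements $n\in N_{m'}$ which give a fixed $b$ form one coset of the subgroup $\hN_L\cap N_{m'}\cap gN_mg^{-1}=\hN_L\cap N_m$. Integrating first over these cosets, we obtain
\[
\cJ_P(t)=\int_{\hB^-\cap N_{m'}gN_m}\psi_0(-\mathcal{F}(b))\,e^{-\val(b)}\,d^\times b .
\]
This is the last assertion of the theorem. Since $\cL_{-\lambda}\otimes\omega_{G/P}^{-1}=\cL_{-\mu}$, the first equality follows from Corollary \ref{cor:extremes}(a). The second is the localization formula on $G/P$.
\end{proof}

\begin{rem}
The ampleness hypothesis cannot be dropped. Suppose that $\cL_{-\lambda}$ is the canonical bundle, so that $\mu=0$ and $g=t\varpi^{2\rho_P}\dw_P$ lies in $K$. By \eqref{E:onecoset}, \eqref{E:JH} and Lemma \ref{lemma:iwasawa}, we have $\cJ_P(t)=H(g)$. Theorem \ref{thm:main1} and Lemma \ref{lemma:St}(d) then give
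\[
\cJ_P(t)=\Kl_P(t)=q^{-d_P}\sum_{b=n_1gn_2\,\in\,\sB^-\cap\sN g\sN}\phi(n_1)^{-1}\phi(n_2)^{-1}.
\]
Thus the reduced Kloosterman sum of smallest modulus is the exponential sum of the mirror over $\mathbb{F}_q$. For a projective space it is a hyper-Kloosterman sum. For minuscule $G/P$, Lam and Templier \cite{LT} identified the corresponding $D$-module with the quantum connection.
\end{rem}

\appendix
\section*{Appendix. The Steinberg representation}
\setcounter{thm}{0}
\renewcommand{\thethm}{A.\arabic{thm}}

Theorem \ref{thm:main1} applies to every irreducible generic representation with a nonzero Iwahori-fixed vector. Indeed, such a representation is a constituent of some $I_\tau$. It is the only generic constituent, because taking coinvariants is exact and the coinvariants of $I_\tau$ are one-dimensional. An irreducible subrepresentation of the space of Whittaker functions of $I_\tau$ is generic, so it is the Whittaker model of this constituent. Hence the constituent has the same Bessel function as $I_\tau$.

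For the Steinberg representation of $\hG$ the Euler characteristic can be evaluated. We use the specialization by which Anderson, Mihalcea and Su \cite[Appendix]{MS} prove the Kostant--Macdonald formula.

\begin{cor}
Keep the notation of Theorem \ref{thm:main1}, and assume that $\nu-\mu$ is in the root lattice. Then the Bessel function of the Steinberg representation is
\[
\cJ_P(t)=(-q)^{-\dim G/Q}\,q^{-\h(\nu)}\,\Kl_P^M(t\varpi^{2\rho_Q-\nu})\prod_{\alpha\in R^+\setminus R_M}\frac{1-q^{\h(\alpha)+1}}{1-q^{\h(\alpha)}}.
\]
The product is the Poincar\'e polynomial of $G/Q$.
\end{cor}
\begin{proof}
Define $\tau$ by $e^\gamma(\tau)=q^{\h(\gamma)}$ for all weights $\gamma$. Then $I_\tau$ is the space of locally constant functions on $\hB^-\backslash\hG$, whose generic constituent is the Steinberg representation. If $w\ne1$, there is a positive root $\alpha$ such that $-w\alpha$ is simple, and then $1-qe^{w\alpha}(\tau)=0$. So only $w=1$ contributes to \eqref{E:push}, and
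\[
p_ME_\nu(\tau)=q^{-\h(\nu)}\prod_{\alpha\in R^+}\frac{1-q^{\h(\alpha)+1}}{1-q^{\h(\alpha)}}.
\]
For $\nu=0$ this identifies the product with $p_G$. The same argument for $M$ identifies the part of the product over $R^+\cap R_M$ with $p_M$. Divide by $p_M$ and apply Theorem \ref{thm:main1}.
\end{proof}

\end{document}
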